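\documentclass[10pt]{article}
\usepackage{mathptmx,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{ubit}{Uniform Bounded Image Theorem}
\newtheorem*{ufpt}{Uniform Fixed Point Theorem}
\newtheorem*{theo}{Theorem}
\theoremstyle{definition}
\newtheorem*{problem}{Problem}
\newtheorem*{question}{Question}
\newcommand{\HH}{\mathbb H}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathcal T}
\newcommand{\PP}{\mathcal P}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}
\title{\textbf{Iterated skinning maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\small
\textsc{King Richard.} \dots\ lions make leopards tame.\\
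\textsc{Mowbray.} Yea, but not change his spots.\\
\hspace*{10em}---\textit{Richard II}, I.i
\end{quote}

\noindent
Let $M$ be a compact oriented hyperbolizable $3$--manifold with incompressible boundary, not necessarily connected, and let $\partial_0M$ be the union of the boundary components that are not tori. We suppose that $\partial_0M$ meets each component of $M$ and that no essential loop in it is homotopic into a boundary torus. We set
\[
\chi_0=|\chi(\partial_0M)|.
\]
A point $X$ of the Teichm\"uller space $\T(\partial_0M)$ is the conformal boundary of a geometrically finite structure $M_X$ on $M$. The covers of $M_X$ belonging to the components of $\partial_0M$ are quasifuchsian, and the conformal structures at their far ends define W.~Thurston's \textbf{skinning map}
\[
\sigma_M\colon\T(\partial_0M)\to\T(\overline{\partial_0M}).
\]

A free orientation reversing involution $\tau$ of $\partial_0M$ glues $M$ to itself, and a fixed point of
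\[
F=\tau\circ\sigma_M\colon\T(\partial_0M)\to\T(\partial_0M)
\]
yields a hyperbolic structure on $M/\tau$. Finding one is the last step in the hyperbolization of Haken manifolds \cite{morgan,mcmullen}. Call the gluing \textbf{admissible} if $M/\tau$ is connected and atoroidal and some component of $M$ is not an interval bundle over a closed surface.

Thurston asserted that, for an admissible gluing, some iterate of $F$ has bounded image. When $M$ is acylindrical the first iterate will do, and a proof was published by Kent \cite{kent}, who recorded that none was known in general. J.~Brock, K.~Bromberg, R.~Canary, and Y.~Minsky later bounded $\sigma_M$ away from the essential annuli of $M$ \cite{bbcm}, and C.~Lecuire and K.~Ohshika proved the assertion when $M/\tau$ is closed.

\begin{theo}[Lecuire--Ohshika \cite{lo}]
Suppose that the gluing is admissible, that $M/\tau$ is closed, and that $\tau$ preserves no component of $\partial M$. Then $F^n$ has bounded image for some $n$ depending only on $M$.
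\end{theo}

These proofs study divergent sequences of structures on one manifold. The bounds they produce depend on $M$ and $\tau$ in an unknown way, and so they do not say how close an iterate is to the solution. Two questions about this are posed in \cite{kent}.

\begin{problem}[Kerckhoff]
Make Thurston's fixed point theorem effective.
\end{problem}

\begin{question}[Minsky]
When $M$ is acylindrical, does $\chi_0$ alone control the diameter of the image of $\sigma_M$?
\end{question}

The quantitative results in the literature concern the acylindrical case. The diameter is bounded in terms of volume in \cite{kent}, for manifolds with deep collars in \cite{km}, along thick rays in \cite{bkm}, and for reflection groups by Y.~Luo and Y.~Zhang \cite{lz}. C.~McMullen's contraction theorem \cite{mcmullen} is made quantitative in \cite{bd,cd}.

We allow essential annuli and arbitrary gluing maps.

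\begin{ubit}
For every admissible gluing, the image of $F^{4\chi_0}$ has diameter at most a constant depending only on $\chi_0$.
\end{ubit}

\begin{ufpt}
There are $C,a>0$ depending only on $\chi_0$ with the following property. For every admissible gluing, $F$ has a unique fixed point $X^*$, and
\[
d\big(F^k(X),X^*\big)\le Ce^{-ak}
\]
for all $X$ in $\T(\partial_0M)$ and all $k\ge4\chi_0$.
\end{ufpt}

So the number of steps needed to reach a given accuracy is known in advance from the topology of the cutting surface. It does not depend on the pieces, on the gluing map, or on the initial guess. In particular, after enlarging $C$, each component of $M_{F^k(X)}$ is $(1+Ce^{-ak})$--bilipschitz to the corresponding cover of the hyperbolic manifold $M/\tau$, by Corollary B.23 of \cite{renorm}. This is our answer to Kerckhoff. The first step of the argument, taken alone, answers Minsky's question affirmatively; see Theorem \ref{nostripes}.

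Some dependence on $\chi_0$ is unavoidable. Kent's flexible manifolds \cite{kent} show this for the diameter, and cutting along many parallel copies of a surface shows that the number of steps must grow linearly. We do not compute our constants, and we do not treat rank--one cusps or orbifolds. The proof does not use the earlier bounded image theorems, the compactness of deformation spaces, or the hyperbolicity of $M/\tau$.

\bigskip\noindent
Here is an outline. A skinning surface is tiled, up to measure zero, by images of components of the domain of discontinuity, McMullen's leopard spots. Iteration produces a finer tiling of $F^k(X)$. Some tiles are disks, which we call spots. The others, called stripes, are essential subsurfaces created by essential annuli. For an admissible gluing the stripes are gone after $4\chi_0$ steps. The topology of the tiling does not depend on $X$, and we show that it then determines the conformal structure up to a bounded error.

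The comparison is made with a form of O.~Schramm's transboundary extremal length \cite{schramm}; Luo and Zhang \cite{lz} use a related discrete extremal length for reflection groups. For round spots it would be enough to bound the sum of their squared diameters by area. Our spots may have almost no area. To get around this we adapt an idea of B.~Esmayli and K.~Rajala \cite{er}, see also \cite{lr}. A spot that is not nearly straight forces paths to make a detour, and the detour pays for ignoring all the smaller spots in a disk nearby.

Two difficulties remain. First, the stripes must be controlled while they pass through gluing maps about which nothing is known. In Section \ref{separating} we show that each tile stays surrounded by annuli of definite modulus, by a pigeonhole argument descended from Thurston's work on uniform injectivity and window frames \cite{thurstonI,thurstonIII}. Second, near short geodesics the spots may be nearly straight, and arbitrarily many may crowd together, so that both hypotheses of \cite{er} can fail. In Section \ref{packing} we handle this with potential theory in $\HH^3$.

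\section{The terrain}

A quantity is \textbf{bounded} if it has an upper bound depending only on $\chi_0$ and the constants in the hypotheses at hand, and \textbf{definite} if it has such a positive lower bound. We write $C$ and $c$ for bounded and definite constants, and $x\asymp y$ when $x/y$ is both. Products of Teichm\"uller spaces carry the supremum metric.

We use the upper half--space model. The \textbf{top} of a disk $B=B(z,r)$ in $\C$ is the point $(z,r)$ of $\HH^3$, and $tB$ is the disk $B(z,tr)$. Points of $\HH^3$ are \textbf{near} if the distance between them is bounded, and a disk is near a point or another disk if its top is.

\subsection{Kleinian groups}

Our groups are torsion free. A point is \textbf{$\epsilon$--thin} if some nontrivial element moves it less than $\epsilon$, and \textbf{$\epsilon$--thick} otherwise. The following facts are standard, see \cite{bm}.

\begin{itemize}
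\item[(K1)] Given $L$, if $\epsilon$ is small enough, then the elements moving an $\epsilon$--thin point at most $L$ all commute. If one is loxodromic, they lie in a maximal cyclic subgroup, which is its own normalizer.
\item[(K2)] The number of elements moving an $\epsilon$--thick point at most $L$ is bounded in terms of $\epsilon$ and $L$.
\end{itemize}
An element of complex translation length $\ell+i\theta$ moves a point at distance $r$ from its axis by the amount $d$ given by
\begin{equation}\label{disp}
\sinh^2(d/2)=\cosh^2r\,\sinh^2(\ell/2)+\sinh^2r\,\sin^2(\theta/2).
\end{equation}

\subsection{Surfaces}

Let $\Sigma$ be a complete orientable hyperbolic surface without cusps, not a disk, with $|\chi(\Sigma)|\le\chi_0$. Suppose that the geodesics bounding its convex core have bounded length. The Collar Lemma and the Gauss--Bonnet Theorem give the following, see \cite{buser}.

\begin{itemize}
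\item[(S1)] Each point of the convex core lies on an essential loop of bounded length.
\item[(S2)] Given $L$ and $\epsilon$, there are boundedly many primitive closed geodesics of length at most $L$. The points at which the shortest essential loop has length in $[\epsilon,L]$ are covered by boundedly many sets of diameter $\epsilon$.
\item[(S3)] If $\Sigma$ is not an annulus, each $\epsilon$--thick point of the convex core lies on two noncommuting loops of bounded length. Each closed geodesic of length at most $L$ is homotopic to a loop of bounded length at such a point, with $\epsilon$ definite.
\end{itemize}

For closed Riemann surfaces and simple closed curves $\alpha$ and $\beta$, we have the formulas of Kerckhoff \cite{kerckhoff} and Gardiner--Masur \cite{gm}:
\begin{equation}\label{ext}
d(Y,Y')=\frac12\log\sup_\beta\frac{\Ext_Y(\beta)}{\Ext_{Y'}(\beta)},
\qquad
\Ext_Y(\beta)=\sup_\alpha\frac{i(\alpha,\beta)^2}{\Ext_Y(\alpha)}.
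\end{equation}

\subsection{Centers and scales}

Let $O$ be a Jordan domain and $\xi\in O$. Move $\xi$ to $\infty$, let $B(z,r)$ be the smallest closed disk containing $\widehat\C-O$, and put $q_O(\xi)=(z,3r)$. This is the nearest point retraction onto the $(\log3)$--neighborhood of the convex hull of $\widehat\C-O$. It is natural under M\"obius transformations, and it is Lipschitz from the hyperbolic metric of $O$ with a universal constant \cite{em}.

Now let $Y=D/H$ be a closed surface, where $D\subset\C$ is a bounded Jordan domain and $H$ is quasifuchsian. The \textbf{scale} $s(z)$ at $z\in D$ is the radius of the largest round disk about $z$ that lies in $D$ and embeds in $Y$. The function $s$ is $1$--Lipschitz. By Koebe's theorem, the metric $|dz|/s(z)$ is independent of the uniformization up to a factor of four. In this metric the collars of short geodesics are uniformly bilipschitz to flat cylinders of circumference one.

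\begin{lemma}\label{scale}
Let $|\chi(Y)|\le\chi_0$, let $z\in D$, and let $\delta=\dist(z,\partial D)$. Some nontrivial $h\in H$ moves $(z,t)$ at most $Cs(z)/t$ for all $t$ in $[s(z),\delta]$.
\end{lemma}
\begin{proof}
If $s(z)\ge\delta/100$, this follows from (S1), as $q_D(z)$ is near $(z,\delta)$. Otherwise $B(z,2s(z))$ does not embed in $Y$, and some $h$ moves one of its points by at most $Cs(z)/\delta$ in the hyperbolic metric of $D$. As $h$ is not elliptic, the same holds throughout $B(z,\delta/2)$. So $|h(w)-w|\le Cs(z)$ on this disk, and the estimate follows.
\end{proof}

\section{Spots and stripes}\label{patterns}

Let $X\in\T(\partial_0M)$, and write each of its components as $U/\Gamma_U$ with $U$ a Jordan domain. A \textbf{pattern} on $X$ is a family of disjoint connected open sets whose union has full measure. We require that each lift $V\subset U$ of a member be a Jordan domain whose stabilizer $A$ is finitely generated, and that
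\[
\overline V\cap\partial U=\Lambda(A),
\]
where $\Lambda$ denotes the limit set. By Carath\'eodory's theorem the choice of $U$ does not matter. A member, or any of its lifts, is a \textbf{spot} if $A$ is trivial and a \textbf{stripe} otherwise. We also require that no two stripes be homotopic annuli. So there are at most $3\chi_0$ stripes.

If $V$ is a spot, $U-\overline V$ is an annulus. If $V$ is a stripe, each component of $U-\overline V$ is a strip between an arc of $\partial U$ and an arc of $\partial V$, and has infinite cyclic stabilizer in $A$. In both cases $(U-\overline V)/A$ is a union of annuli. The pattern is \textbf{$m$--separated} if all such annuli have modulus at least $m$. The \textbf{trivial pattern} consists of the components of $X$, and is vacuously $1$--separated.

\subsection{Skinning a pattern}

The following notation is in force through Section \ref{packing}. Let $\Gamma$ uniformize a component of $M_X$. The components of its domain of discontinuity are Jordan domains with convex cocompact quasifuchsian stabilizers, and its limit set has measure zero. Fix one component $U_0$, with stabilizer $H$, and let
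\[
D=\widehat\C-\overline{U_0}.
\]
Then $Y=D/H$ is a component of $\sigma_M(X)$. Given a lifted stripe $V$, we always write $U$ for the component containing it, $A$ for its stabilizer, and $O=\widehat\C-\overline V$.

Lift a pattern on $X$ to the domain of discontinuity. The lifts that are not in $U_0$ fill $D$ up to measure zero, and each is equal to or disjoint from any of its translates. By the theorem of Susskind and Swarup \cite{ss}, the group $A\cap H$ of a lifted stripe $V\subset D$ is finitely generated, and
\[
\overline V\cap\partial D=\Lambda(A)\cap\Lambda(H)=\Lambda(A\cap H).
\]
So there are three kinds of lifts in $D$. The lifts of spots are the \textbf{old spots}. The lifted stripes with $A\cap H=1$ are the \textbf{new spots}. The remaining lifted stripes descend to essential subsurfaces of $Y$.

It remains to merge homotopic annuli. Given $\gamma$ in $H$, consider the lifted stripes in $D$ with $A\cap H=\langle\gamma\rangle$. There are finitely many, since each $A$ has finitely many conjugacy classes of a given length, and $\langle\gamma\rangle$ has finite index in its centralizer. They run between the fixed points of $\gamma$, and so are linearly ordered across $D$. Replace them by the single strip bounded by the outer sides of the first and the last. Any other lift meeting this strip lies inside it and is therefore an old or new spot, which we discard. The resulting strips are disjoint, and we obtain a pattern on $Y$. Every lifted member of the original pattern in $D$ lies in a lifted member of the new one.

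Let $\tau$ be any orientation reversing homeomorphism of $\partial_0M$, and let $F=\tau\circ\sigma_M$. Starting from the trivial pattern, we obtain a pattern on each $F^k(X)$.

This construction is topological. A quasiconformal map $X\to X'$ respecting the markings lifts to a quasiconformal conjugacy of Kleinian groups, which descends to a quasiconformal map $\sigma_M(X)\to\sigma_M(X')$. By induction we have the following.

\begin{lemma}\label{natural}
For any $X$, $X'$, and $k$, there is a quasiconformal homeomorphism $F^k(X)\to F^k(X')$ that respects the markings and carries pattern to pattern. \qed
\end{lemma}

We have no control over the dilatation of this map, and will need none.

\section{Separating}\label{separating}

From here through Section \ref{packing}, the pattern on $X$ is $m$--separated, and our constants may depend on $m$.

Let $V$ be a lifted stripe. The ends of the hyperbolic surface $O/A$ correspond to the annuli of $(U-\overline V)/A$. So its boundary geodesics have length at most $\pi/m$, and (S1)--(S3) apply to it. Let $O_L$ be the set of points of $O$ moved at most $L$ by a nontrivial element of $A$.

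\begin{lemma}\label{exterior}
There is a bounded $L$ such that $O_L$ contains every point of $O-U$, and every point of $U-\overline V$ at which $\partial U$ has harmonic measure at least $1/2$.
\end{lemma}
\begin{proof}
Choose $L>\pi/m$ so that $O_L/A$ contains the convex core, by (S1). Displacement increases along rays leaving the core. So the complement of $O_L/A$ is a union of connected neighborhoods of the ends.

The core curve of each annulus of $(U-\overline V)/A$ has length at most $\pi/m$ in that annulus, and hence in $O/A$. So these neighborhoods miss the core curves, and lie in the halves of the annuli adjacent to $V$. In those halves the harmonic measure of $\partial U$ is less than $1/2$.
\end{proof}

We fix this $L$.

\begin{theorem}[Separation]\label{separation}
The pattern on $\sigma_M(X)$ is $m'$--separated, where $m'>0$ depends only on $m$ and $\chi_0$.
\end{theorem}
\begin{proof}
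An old spot is surrounded by an annulus of modulus $m$ in $U\subset D$, and merging creates no new complementary annuli. So let $V\subset D$ be a lifted stripe, and let $N$ be a component of $D-\overline V$. It covers an annulus of $(D-\overline V)/(A\cap H)$, whose core geodesic has length $\ell$, say. We must bound $\ell$, and we may assume that it is large.

Let $\zeta\in N$ lie over this geodesic. At $\zeta$, the harmonic measures of $\partial V$ and $\partial U_0$ in $N$ are both $1/2$. A path from a point of $U$ must meet $\partial U$ before or when it reaches $\partial U_0$, and so $\zeta\in O_L$ by Lemma \ref{exterior}.

Move $\zeta$ to $\infty$. The sets $\overline V$ and $\overline{U_0}$ either meet or bound an annulus of small modulus, so the distance between them is at most the smaller of their diameters. Since they have equal harmonic measure, Beurling's projection theorem shows that their diameters are comparable. It follows that $q_O(\zeta)$ is near $q_D(\zeta)$, and that for a universal $\epsilon\in(0,1)$,
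\begin{equation}\label{balls}
\text{the $2\epsilon$--ball about $\zeta$ in $D$ lies in the $\tfrac12$--ball about $\zeta$ in $N$.}
\end{equation}

Suppose that $q_D(\zeta)$ is $\epsilon_1$--thin for $\Gamma$, where $\epsilon_1$ is a small definite constant. By (K1) and (S3), some nontrivial $h\in H$ moves $\zeta$ less than $\epsilon$ in $D$. Also some nontrivial $a\in A$ moves $\zeta$ at most $L$ in $O$. By (K1), both lie in a maximal cyclic group $\langle\rho\rangle$. In the torus $(\widehat\C-\mathrm{Fix}\,\rho)/\langle\rho\rangle$, the domains $V$ and $U_0$ project to embedded essential annuli that are disjoint or nested. These are homotopic, and so
\[
A\cap\langle\rho\rangle=H\cap\langle\rho\rangle.
\]
Thus $h\in A\cap H$. By \eqref{balls}, $h$ preserves $N$ and $\ell\le1/2$, a contradiction.

So all such points $q_D(\zeta)$ are $\epsilon_1$--thick, and the points $\zeta$ have definite injectivity radius in both $Y$ and $O/A$. Take points $\zeta_t$ at unit spacing over half of the core geodesic. By (S2), a definite fraction of them have images within $\epsilon$ of one another in both $Y$ and $O/A$. Let $\zeta_0$ be one of these. For each of the others choose $h_t\in H$ and $a_t\in A$ with
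\[
d_D(h_t\zeta_t,\zeta_0)\le\epsilon
\quad\text{and}\quad
d_O(a_t\zeta_t,\zeta_0)\le\epsilon.
\]
The elements $h_ta_t^{-1}$ move $q_D(\zeta_0)$ a bounded distance. If $\ell$ is large enough, then $h_ta_t^{-1}=h_ua_u^{-1}$ for some $t\ne u$, by (K2). The element
\[
g=h_u^{-1}h_t=a_u^{-1}a_t
\]
lies in $A\cap H$, and $d_D(g\zeta_t,\zeta_u)\le2\epsilon$. By \eqref{balls}, $g$ preserves $N$, and the images of $\zeta_t$ and $\zeta_u$ in the annulus are within $1/2$ of one another. But they are at distance at least one.
\end{proof}

From now on we choose the coordinate so that $\infty\in U_0$. The \textbf{center} of a lifted stripe $V\subset D$ is
\[
q_V=q_O(\infty).
\]
It is near $(z,\diam V)$ for any $z$ in $\overline V$. By Lemma \ref{exterior}, a nontrivial element of $A$ moves $q_V$ a bounded distance.

\begin{lemma}\label{size}
If $V$ is a new spot and $z\in V$, then $\diam V\le Cs(z)$. In particular, $V$ has bounded diameter in the metric $|dz|/s$.
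\end{lemma}
\begin{proof}
By Theorem \ref{separation}, $\diam V\le C\dist(z,\partial D)$. If $s(z)$ were much smaller than $\diam V$, Lemma \ref{scale} would give a nontrivial $h\in H$ moving $q_V$ very little. By (K1), $h$ would share a power with a nontrivial element of $A$, whereas $A\cap H=1$.
\end{proof}

\section{Bending}

Let $0<\eta<1$. A disk $B\subset\C$ is an \textbf{$\eta$--bend} of a set $V$ if $V\cap B$ contains an arc whose Euclidean convex hull contains $\eta B$. This notion depends on the choice of the point at infinity. The next two lemmas are proved by compactness, and concern only a Jordan domain and one or two M\"obius transformations.

\begin{lemma}\label{two}
Let $V$ be a lifted stripe, and suppose that two noncommuting elements of $A$ move a point $\xi$ a bounded distance in $O$. Then, for any choice of the point at infinity, $V$ has an $\eta$--bend near $q_O(\xi)$, with $\eta$ definite.
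\end{lemma}
\begin{proof}
If not, there are examples $V_n,\xi_n,a_n,b_n$ with $q_{O_n}(\xi_n)=(0,1)$ and with no $(1/n)$--bend within distance $n$ of this point. After passing to a subsequence, $a_n$ and $b_n$ converge to elements $a$ and $b$, which generate a discrete nonelementary group \cite{jk}. We may also assume that the $\overline{V_n}$ converge to a nondegenerate continuum $K$, which is invariant under this group.

Call a nondegenerate Hausdorff limit of arcs in the $V_n$ a \emph{thread}. The group permutes the threads, and every point of $K$ lies on arbitrarily small threads. A thread contained in $\C$ is a straight segment, as otherwise the $V_n$ would have bends of a fixed size.

Let $J\subset\C$ be a thread, and let $E$ be the circle through $\infty$ containing it. For each $g$ in $\langle a,b\rangle$, either $g^{-1}\infty\in J$ or $gJ$ is a segment. In both cases $g^{-1}\infty\in E$. So $E$ contains the limit set of $\langle a,b\rangle$, and does not depend on $J$. Thus $K\subset E$. As a nonelementary group preserves no arc, $K=E$.

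Choose a point on each side of $E$. The elements $a_n^2$ and $b_n^2$ move both points a bounded distance in $O_n$, while the distance between the points in $O_n$ tends to infinity. By convexity of displacement, these two elements have bounded displacement along longer and longer geodesic segments. By the Margulis Lemma, this is impossible for noncommuting elements of a torsion free Fuchsian group.
\end{proof}

\begin{lemma}\label{straight}
Let $V\subset D$ be a lifted stripe. Either $V$ has an $\eta$--bend near $q_V$, with $\eta$ definite, or $q_V$ is near the axis of an element of $A$ whose translation length in $O$ is at most $L$.
\end{lemma}
\begin{proof}
By Lemma \ref{exterior}, a nontrivial $a\in A$ moves $\infty$ at most $L$ in $O$. Some power $b$ of $a$ moves it by an amount in $[1,L+1]$.

If the lemma fails, there are examples $V_n,b_n$ in which the $\overline{V_n}$, suitably normalized, converge to the segment $[-1,1]$, and the axes of the $b_n$ leave every compact set. We may assume that $b_n$ converges to some $b$, which preserves the segment. The hyperbolic metrics of the $O_n$ converge to that of $\widehat\C-[-1,1]$. Since $b_n^2$ moves $\infty$ at least as far as $b_n$ does, neither $b$ nor $b^2$ is the identity. So $b$ is hyperbolic with fixed points $\pm1$, and the axes converge after all.
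\end{proof}

Say that a primitive element $\gamma$ of $A$ is \textbf{short} if its translation length in $O$ is at most $L$. By (S2), the pairs $(V,\gamma)$ with $\gamma$ short fall into boundedly many $\Gamma$--orbits.

\begin{lemma}\label{anchor}
To each such pair we may equivariantly assign a point $p\in\HH^3$, its \textbf{anchor}, with the following properties.
\begin{enumerate}
\item The point $p$ has definite thickness for $\Gamma$, and $\gamma$ moves it a bounded distance.
\item The point $p$ is near an $\eta$--bend of $V$, with $\eta$ definite, or is near a disk contained in $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $A$ is not cyclic, (S3) gives $\xi\in O$ that is moved a bounded distance by $\gamma$ and by an element of $A$ not commuting with $\gamma$. Take $p=q_O(\xi)$, and apply (K1) and Lemma \ref{two}.

If $A$ is cyclic, then $\gamma$ has translation length at most $\pi/m$ in $U$. Apply (S3) to $U/\Gamma_U$ to find a point $\xi\in U$ with the same property for $\Gamma_U$, and take $p=q_U(\xi)$.

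In either case the conclusions hold for every choice of the point at infinity. So they hold for all translates of $p$. Here $p$ is chosen up to the action of $\langle\gamma\rangle$, the stabilizer of the pair.
\end{proof}

We fix a definite $\eta$ for which Lemmas \ref{straight} and \ref{anchor} hold.

\section{Packing}\label{packing}

A family $\PP$ of disks is \textbf{$\kappa$--dense} for a collection of bends if the top of each bend is within $\kappa$ of the top of a member of $\PP$. A set \textbf{survives} $\PP$ if it is contained in no member of $\PP$.

\begin{proposition}[Packing]\label{pack}
Let $\PP$ be $\kappa$--dense for the $\eta$--bends of all lifted stripes. For any $z\in D$, the new spots that meet $B(z,s(z)/2)$ and survive $\PP$ satisfy
\[
\sum(\diam V)^2\le C\,s(z)^2,
\]
where $C$ depends only on $\chi_0$, $m$, and $\kappa$. The same inequality holds for the sum over all new spots meeting this disk, with a constant that may depend on $\Gamma$ and the pattern but not on $z$.
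\end{proposition}

\subsection{Sheaves}

Fix a small definite $\epsilon$, much smaller than the thickness of the anchors, and small enough for the applications of (K1) below. A lifted stripe $V\subset D$ is \textbf{deep} if $q_V$ is $\epsilon$--thin. In this case the elements moving $q_V$ a bounded distance lie in a maximal cyclic group $\langle\rho\rangle$, which meets $A$ nontrivially. The \textbf{sheaf} of $V$ is the set of translates $\rho^jV\subset D$ whose centers are moved less than $\epsilon$ by a nontrivial power of $\rho$. A stripe that is not deep is a sheaf by itself.

Sheaves may be arbitrarily large, because a curve in $\partial_0M$ may be a high power in $\pi_1M$.

\begin{lemma}\label{mult}
The centers lying in a unit ball of $\HH^3$ belong to boundedly many sheaves.
\end{lemma}
\begin{proof}
It is enough to consider distinct translates $g_jV$ of one lifted stripe. The points $\xi_j=g_j^{-1}\infty$ lie in $O_L$. We are free to change each $g_j$ by an element of $A$.

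Consider the translates that are not deep. Their $\xi_j$ have definite injectivity radius in $O/A$. By (S2), they fall into boundedly many classes, in each of which we may take the $\xi_j$ within distance one of each other. Within a class, the elements $g_jg_1^{-1}$ move the thick center of $g_1V$ a bounded distance. By (K2) their number is bounded.

Now consider the deep translates. Each $\xi_j$ is moved at most $L$ by a short element of $A$. By (S2), they fall into boundedly many classes, in each of which we may take this element to be the same $\gamma$. By (K1), the elements $g_j\gamma g_j^{-1}$ lie in a single maximal cyclic group $\langle\rho\rangle$. So $g_jg_1^{-1}$ normalizes $\langle\rho\rangle$ and lies in it. Thus each class lies in a single sheaf.
\end{proof}

\begin{lemma}\label{sheaf}
Let $V$ be a new spot, let $z\in V$, and let $V^*$ be a member of its sheaf of largest diameter. Then $\diam V^*\le Cs(z)$, and the sum of the squared diameters of the members of the sheaf is at most $C(\diam V^*)^2$.
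\end{lemma}
\begin{proof}
By Lemma \ref{size}, we may assume that $V$ is deep. Let $\gamma=\rho^{\,n}$ generate $A\cap\langle\rho\rangle$. It is short. Since $\gamma\notin H$, no translate $V_j=\rho^jV$ lies in $U_0$. Let $z_\pm$ be the fixed points of $\rho$, and use the coordinate
\[
w=\log\frac{z-z_+}{z-z_-}\in\C/2\pi i\Z,
\]
in which the point at infinity is $0$. The translations of $\C$ covering powers of $\rho$ form a lattice $\mathbb L$. Let $\lambda$ be a shortest vector covering $\gamma$.

The anchor of $\gamma$ is thicker than $q_V$, and so it lies at a distance $r_0>1$ from the axis. By \eqref{disp}, we have $|\lambda|\le Ce^{-r_0}$, while $|v|\ge ce^{-r_0}$ for all nonzero $v$ in $\mathbb L$. So
\begin{equation}\label{lattice}
|v|\ge c|\lambda|\quad\text{for all nonzero }v\in\mathbb L,
\end{equation}
with $c$ independent of $\epsilon$.

Let $\delta_j=\min\{1,\dist(0,V_j)\}$, measured in the cylinder. Then
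\[
\diam V_j\asymp|z_+-z_-|/\delta_j,
\]
and the center of $V_j$ is at distance $\log(1/\delta_j)+O(1)$ from the axis, and at distance more than one. By \eqref{disp} and \eqref{lattice}, the translate $V_j$ belongs to the sheaf if $\delta_j\ge C|\lambda|/\epsilon$, and only if $\delta_j\ge c|\lambda|/\epsilon$. Moreover, $\gamma$ moves the center of each member of the sheaf at most $C\epsilon$.

The displacement of $\gamma$ decreases as one descends the vertical geodesic to $z_+$. If $\diam V^*\ge s(z_+)$, then $\gamma$ moves $(z_+,s(z_+))$ at most $C\epsilon$. By Lemma \ref{scale} and (K1), $\gamma$ then shares a power with a nontrivial element of $H$, which is false. So $\diam V^*<s(z_+)$, and $s(z_+)\le Cs(z)$ by Lemma \ref{size}.

For the sum, note that the segment from $0$ to $\lambda$ misses $V$. So $V$ lifts to a connected set $\widetilde V\subset\C$ with period $\lambda$. This set is disjoint from its translates under $\mathbb L-\Z\lambda$, and so $\lambda$ is primitive in $\mathbb L$. Let $y$ be the signed distance from the line $\mathbb R\lambda$, and write $y(\mathbb L)=t\Z$ with $t>0$. By \eqref{lattice},
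\[
t\ge c|\lambda|.
\]
Also $|y(2\pi i)|=nt$. Let $I$ be the interval $y(\widetilde V)$. After reindexing, the distance from $0$ to $V_j$ lies between $t_j$ and $t_j+|\lambda|$, where
\[
t_j=\dist(nt\Z,\ I+jt)\le\pi.
\]
So $\delta_j\asymp t_j$ on the sheaf.

The nonzero $t_j$ form two arithmetic progressions with difference $t$ whose first terms are at most $t$. So the least value $t_*$ taken on the sheaf satisfies $t_*\le t+C|\lambda|/\epsilon\le Ct$. Summing over the sheaf,
\[
\sum t_j^{-2}\le2\sum_{k\ge0}(t_*+kt)^{-2}\le Ct_*^{-2}.\qedhere
\]
\end{proof}

\subsection{Escaping from a tube}

The next lemma deals with the nearly straight spots. Informally, Brownian motion spends a bounded expected time near a short geodesic before it reaches the anchor.

\begin{lemma}\label{green}
Let $\gamma$ be short, with anchor $p$, and let $R$ be bounded. Let $\mu$ be the volume measure on the $R$--neighborhood of the image of the axis of $\gamma$ in $\HH^3/\Gamma$. Let $g$ be the Green potential of $\mu$ in the complement of the image of the closed unit ball about $p$, extended by zero. Then $g\le C$.
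\end{lemma}
\begin{proof}
Let $\rho$ be the primitive root of $\gamma$ in $\Gamma$, and let $\ell$ be its translation length, which is bounded. The mass of $\mu$ is at most $C\ell$, and so
\begin{equation}\label{energy}
\|\nabla g\|_2^2=\int g\,d\mu\le C\ell\sup g.
\end{equation}
Lift $g$ to $\HH^3$. Its maximum is attained at a point $x$ near the axis, and we may take $x$ near the projection of $p$ to the axis. Since $\Delta g\ge-1$, the mean of $g$ over the unit ball about $x$ is at least $\sup g-C$.

Join $x$ to $p$ by unit balls $B_0,\dots,B_k$ with consecutive centers at most one apart, so that $B_j$ is at distance $j+O(1)$ from the axis. As $\gamma$ moves $p$ a bounded distance, \eqref{disp} gives $k\le C+\log(1/\ell)$.

We claim that the concentric ball of radius two around each $B_j$ projects to $\HH^3/\Gamma$ with multiplicity at most $C(1+e^{-j}/\ell)$. For the balls near $p$, this follows from (K2). On the others, $\gamma$ has such small displacement that only powers of $\rho$ identify points, by (K1), and these are counted by \eqref{disp}.

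By the Poincar\'e inequality, the means of $g$ on $B_j$ and $B_{j+1}$ differ by at most $C(1+e^{-j}/\ell)^{1/2}\|\nabla g\|_2$. The mean on $B_k$ is zero. Summing, and using \eqref{energy},
\[
\sup g\le C+C\ell^{-1/2}\|\nabla g\|_2\le C+C\sqrt{\sup g}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{pack}}

Take any finite set of sheaves, each containing a new spot that meets $B(z,s(z)/2)$ and survives $\PP$. Let $\mathcal Q$ be the list of the centers of their largest members. Let $\nu$ be the sum of the volume measures on the unit balls about the points of $\mathcal Q$. By Lemma \ref{mult}, $\nu$ has bounded density. Let $u$ be its Green potential in $\HH^3$, and let $\|u\|$ be the supremum of $u$, which is finite.

The Green function of $\HH^3$ is at least $ce^{-2d}$ at distance $d$. By Lemmas \ref{size} and \ref{sheaf}, the sum of the squared diameters of all the members of our sheaves is at most
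\[
C\,s(z)^2\,u\big(z,s(z)\big).
\]
So it suffices to bound $\|u\|$.

Call a point of $\HH^3$ \emph{sheltered} if it is at bounded distance from a half--space that misses the support of $\nu$. We claim that
\begin{equation}\label{shelter}
u(x)\le C+(1-c)\|u\|\quad\text{at every sheltered point }x.
\end{equation}
In the half--space, $u$ is harmonic and tends to zero at infinity. So $u(x')\le\|u\|/2$ at some point $x'$ near $x$. Write $u=u_1+u_2$, where $u_1$ is the potential of the part of $\nu$ within distance $d(x,x')+1$ of $x$. Then $u_1\le C$, and $\|u\|-u_2$ is nonnegative and harmonic in this ball. Harnack's inequality gives $\|u\|-u_2(x)\ge c\|u\|$, which proves \eqref{shelter}.

If the half--space over $\frac1{100}P$ meets the support of $\nu$, for some disk $P$, then one of our sheaves lies entirely in $\frac12P$. This is because the closures of the members of a sheaf have a point in common. It cannot happen when $P\in\PP$, by our choice of sheaves. Nor can it happen when $P$ lies in the domain of discontinuity, as the closure of a stripe meets the limit set. So every point near an $\eta$--bend of a lifted stripe is sheltered. By Lemma \ref{anchor}, every point near an anchor is sheltered as well.

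By Lemma \ref{straight}, each point of $\mathcal Q$ is either sheltered or near the axis of a short element. Let $\mathcal S$ be the union of the closed unit balls about the sheltered points of $\mathcal Q$ and about all the anchors. Off $\mathcal S$, the measure $\nu$ is at most a bounded multiple of the sum of the lifts of the measures $\mu$ of Lemma \ref{green}, with one term for each of the boundedly many orbits of short elements.

Let $G$ be the same multiple of the sum of the lifted potentials $g$. Then $0\le G\le C$, and $u-G$ is subharmonic off $\mathcal S$. Since $u$ tends to zero at infinity, the maximum principle and \eqref{shelter} give
\[
\|u\|\le\sup_{\mathcal S}u+C\le C+(1-c)\|u\|.
\]
So $\|u\|$ is bounded.

For the last statement of the proposition, take $\PP$ to be empty. The centers project into a compact subset of $\HH^3/\Gamma$, since the sets $O_L/A$ are compact. So $u$ is at most the lift of the Green potential of a bounded, compactly supported density on $\HH^3/\Gamma$. This potential is bounded, because $\Gamma$ has nonempty domain of discontinuity. \qed

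\section{Shortcuts}

We now show that a small disk inside a bend may be crossed for free without shortening any long journey. This is our version of the detour argument of \cite{er}.

\begin{lemma}\label{shortcut}
Given $\eta$, there are $0<\delta<\epsilon<\eta$ and $C$ such that the following holds. Let $B_1,\dots,B_n$ be $\eta$--bends, with arcs $J_i$ and radii $r_1\ge\dots\ge r_n$. Suppose that $r_j\le\delta r_i$ whenever $i<j$ and $2B_i$ meets $2B_j$. Then there is a pseudometric $d$ on $\C$ such that
\begin{enumerate}
\item $d(x,y)\ge|x-y|$ when $x$ and $y$ lie outside all of the $2B_i$;
\item $d(x,y)\le|x-y|$ locally on the complement of the arcs $J_i$;
\item if $V$ is a connected open set containing each $J_i$ that it meets, then $\diam_dV\le C\diam V$, and $\diam_dV=0$ if $V$ lies in some $\epsilon B_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\epsilon$ much smaller than $\eta^2$, and $\delta=\epsilon/2$. A \emph{step} is a path $K$ in $\C$. It is \emph{free} if, for some $j$, it lies in $\epsilon B_j$ and misses $J_1,\dots,J_j$. A free step costs nothing. Any other step costs $\diam K$ plus tolls. It pays the toll $r_i$ for each $i$ such that
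\[
\text{an endpoint of $K$ lies in $2B_i$, and either $K$ meets $J_i$ or $\diam K>2\epsilon r_i$.}
\]
Let $d(x,y)$ be the infimal cost of a finite chain of steps from $x$ to $y$.

Short segments missing the arcs pay no tolls, and this gives (2). For (3), note that $\diam J_i\ge2\eta r_i$. So a path in $V$ only pays tolls with $r_i\le\diam V/2\epsilon$. The tolls due at one endpoint decrease geometrically, and so their sum is at most $C\diam V$. If $V\subset\epsilon B_j$, then $V$ is too small to contain any of $J_1,\dots,J_j$, and every path in $V$ is free.

For (1), let $e(x)$ be the largest $r_i$ with $x\in2B_i$, or zero if there is none. We prove by induction on $n$ that every chain from $x$ to $y$ costs at least
\begin{equation}\label{claim}
|x-y|-e(x)-e(y).
\end{equation}
This is clear when $n=0$. Let primes refer to the system with $B_1$ removed. Note that $e'\le\delta r_1$ on $2B_1$.

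Call a step \emph{special} if it lies in $\epsilon B_1$ and misses $J_1$. Any other step costs at least its primed cost plus its toll for $B_1$. So a chain without special steps satisfies \eqref{claim}. In general, apply the inductive hypothesis to the parts of the chain before the first special step and after the last. We find that every chain from $x$ to $y$ costs at least
\begin{equation}\label{weak}
|x-y|-e'(x)-e'(y)-4\epsilon r_1+t,
\end{equation}
where $t$ is the total of the tolls paid for $B_1$. This gives \eqref{claim} if $t>0$, or if $x$ or $y$ lies in $2B_1$.

In the remaining case, every step with an endpoint in $2B_1$ misses $J_1$ and has diameter at most $2\epsilon r_1$. Take a maximal subchain that contains a special step and has all of its vertices in $2B_1$. Its ends $x'$ and $y'$ are within $2\epsilon r_1$ of the boundary of $2B_1$.

This subchain cannot stay within $\eta r_1/4$ of the segment $[x',y']$. For if it did, it would cross $B_1$ inside a strip having points of $\eta B_1$ on both sides. The arc $J_1$ also has points on both sides of such a strip, and would meet the subchain. So some vertex $w$ of the subchain is at least $\eta r_1/5$ from the segment, and
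\[
|x'-w|+|w-y'|\ge|x'-y'|+c\eta^2r_1
\]
with $c$ universal. Cut the chain at $x'$, $w$, and $y'$, and apply \eqref{weak} to the four parts. The cost is at least
\[
|x-y|-e'(x)-e'(y)+(c\eta^2-16\epsilon-6\delta)\,r_1,
\]
and \eqref{claim} follows.
\end{proof}

\section{Comparing}

In this section $\tau$ is any orientation reversing homeomorphism of $\partial_0M$, and we suppose that the pattern on $F^n(X)$ has no stripes. By Lemma \ref{natural}, this does not depend on $X$. Constants may depend on $\chi_0$ and $n$.

By Theorem \ref{separation}, the patterns on $X,F(X),\dots,F^n(X)$ are all $m$--separated for a definite $m$. Let $2\eta$ be the least of the constants fixed in Section 4 for these $n$ steps.

Let $Y$ be a component of $F^n(X)$, uniformized by the unit disk $\D$. Triangulate $Y$ with bounded geometry in the metric $|dz|/s$. Thus each lifted triangle $\Delta$ lies in a disk $B(z,s(z)/4)$, and is the image of an equilateral triangle of side $s_\Delta\asymp s(z)$ under a uniformly bilipschitz homeomorphism of $\C$.

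\begin{lemma}\label{global}
Each spot in $\D$ meets boundedly many triangles. If $\PP$ is $\kappa$--dense for the $\eta$--bends of the spots, then the spots that meet $\Delta$ and survive $\PP$ satisfy
\[
\sum(\diam V)^2\le Cs_\Delta^2,
\]
where $C$ may depend on $\kappa$. The sum over all spots meeting $\Delta$ is finite.
\end{lemma}
\begin{proof}
Each spot was a new spot at one of the $n$ steps. So it has the form $\iota(V)$, where $V\subset D$ is a new spot for that step, and $\iota\colon D\to\D$ is a composition of inclusions and Riemann maps. These maps have three properties.
\begin{itemize}
\item For a fixed step, the distinct domains $\iota(D)$ are disjoint.
\item The map $\iota$ carries each lifted stripe in $D$ into a spot, as no stripes remain at the end.
\item A set that embeds in $D/H$ has image embedding in $Y$. So Koebe's theorem gives $|\iota'|\,s\le4\,s\circ\iota$.
\end{itemize}
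By the last property and Lemma \ref{size}, the spots have bounded diameter in the metric $|dz|/s$. This is the first assertion.

Cover $D$ with bounded overlap by disks $B=B(z,s(z)/2)$. Given such a disk, let $\PP_B$ consist of all disks disjoint from $B$, together with all disks in $\frac32B$ whose images under $\iota$ lie in members of $\PP$. We claim that $\PP_B$ is $C$--dense for the $2\eta$--bends of lifted stripes.

Fix a small definite $\theta$. A bend that is not contained in $B$, or that has radius at least $\theta s(z)$, is near a disk disjoint from $B$. On any other bend, $\iota$ is so close to a similarity that the image of its arc gives an $\eta$--bend of a spot. This bend is near a member of $\PP$. If $\theta$ is small enough, that member lies in $\iota(\frac32B)$, and its preimage contains a disk near the original bend. This proves the claim.

Now apply Proposition \ref{pack} and Koebe's distortion theorem, recalling that new spots have bounded hyperbolic diameter. The spots $\iota(V)$ that survive $\PP$ and have $V\cap B\ne\emptyset$ satisfy
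\[
\sum(\diam\iota(V))^2\le C\operatorname{area}\iota(B).
\]
The sets $\iota(B)$ needed to account for the spots meeting $\Delta$ lie in a disk of radius $Cs_\Delta$. For each step they have bounded overlap. Summing over the disks and the steps gives the estimate. Finiteness follows in the same way from the last statement of Proposition \ref{pack}.
\end{proof}

Let $\alpha$ be an essential simple closed curve in $Y$, and let $T_\alpha$ be the tree dual to its lifts, with edges of length one. A \textbf{test map} for $\alpha$ is an equivariant locally Lipschitz map $\varphi\colon\D\to T_\alpha$ that carries compact sets into finite subtrees. We write $|\varphi(V)|$ for the total length of the subtree $\varphi(V)$.

\begin{proposition}\label{test}
There is a test map $\varphi$ with
\[
\sum_V|\varphi(V)|^2\le C\Ext_Y(\alpha),
\]
the sum taken over one lift of each spot of $Y$.
\end{proposition}
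\begin{proof}
Let $\psi$ be the Jenkins--Strebel differential with a single cylinder of height one and core $\alpha$. Its area is $\Ext_Y(\alpha)$. The projection $\varphi_0$ to its leaf space $T_\alpha$ has gradient $|\psi|^{1/2}$. Let $\lambda_\Delta=\sup_\Delta|\psi|^{1/2}$. As $|\psi|$ is subharmonic,
\begin{equation}\label{area}
\sum_\Delta\lambda_\Delta^2s_\Delta^2\le C\Ext_Y(\alpha),
\end{equation}
the sum taken over one lift of each triangle.

Let $\varphi$ agree with $\varphi_0$ on the vertices, and carry each edge at constant speed to a geodesic. Then $\varphi$ is a $C\lambda_\Delta$--Lipschitz map from $\partial\Delta$ onto a possibly degenerate tripod. We extend it over one triangle $\Delta$ from each orbit.

Take $\epsilon$ and $\delta$ from Lemma \ref{shortcut}. Consider the $\eta$--bends $B$ of spots for which $2B$ lies in the interior of $\Delta$. Choose a maximal family $\{B_i\}$ of these with the property that, whenever $2B_i$ meets $2B_j$ and $i\ne j$, the smaller radius is at most $\delta$ times the larger. Let $\PP$ consist of the disks $\epsilon B_i$ and all disks disjoint from $\Delta$.

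By maximality, each bend whose double lies in the interior of $\Delta$ is near some $\epsilon B_i$. Any other bend is near a disk disjoint from $\Delta$. So Lemma \ref{global} applies to $\PP$. Since the sum over all spots meeting $\Delta$ is finite, its estimate still holds, with twice the constant, when we keep only a suitable finite set of the $B_i$. Lemma \ref{shortcut} now gives a pseudometric $d$ that dominates the Euclidean metric on $\partial\Delta$ and satisfies
\begin{equation}\label{dsum}
\sum_{V\cap\Delta\ne\emptyset}(\diam_dV)^2\le Cs_\Delta^2.
\end{equation}

A Lipschitz map from a subset of a pseudometric space to a finite tree extends to the whole space with the same constant. So we may extend $\varphi$ to a $C\lambda_\Delta$--Lipschitz map from $(\Delta,d)$ to the tripod. Extend equivariantly to $\D$.

The result is locally Lipschitz away from the arcs of the chosen bends, and these arcs form a compact subset of each spot that contains any. In such a spot $V$, choose a closed disk containing the arcs in its interior. Redefine $\varphi$ there, equivariantly, to be a Lipschitz map into the convex hull of $\varphi(V)$. This gives a test map.

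For each spot $V$, the convex hulls of the original sets $\varphi(V\cap\Delta)$ have connected union, and this union contains the final image of $V$. Each of them lies in a tripod. So
\[
|\varphi(V)|\le C\sum_{\Delta\cap V\ne\emptyset}\lambda_\Delta\diam_{d}V,
\]
where $d$ is the pseudometric belonging to $\Delta$. The sum has boundedly many terms. Now square, and apply \eqref{dsum} and \eqref{area}.
\end{proof}

Let $X'$ be another point of $\T(\partial_0M)$, and let $Y'$ be the component of $F^n(X')$ corresponding to $Y$. Let $f\colon\D\to\D$ be a lift of the map $Y\to Y'$ of Lemma \ref{natural}.

\begin{lemma}\label{cross}
If $\varphi$ is a test map for $\alpha$ on $Y$, and $\varphi'$ is a test map for $\beta$ on $Y'$, then
\[
i(\alpha,\beta)\le\sum_V|\varphi(V)|\,|\varphi'(fV)|.
\]
\end{lemma}
\begin{proof}
Let $\widetilde\alpha$ and $\widetilde\beta$ be geodesic lifts that cross, and let $e$ and $e'$ be the dual edges. Follow $\varphi$ and $\varphi'\circ f$ by the projections to $e$ and $e'$. This gives a map $\Phi\colon\D\to e\times e'$.

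Since $\varphi$ carries a fundamental domain into a finite subtree, the preimage of the interior of $e$ lies within a finite distance of $\widetilde\alpha$. Far from $\widetilde\alpha$, the first coordinate of $\Phi$ is equal to one endpoint of $e$ on one side, and to the other endpoint on the other side. The same holds for the second coordinate and $\widetilde\beta$. By a degree argument, $\Phi$ is onto.

The map $f$ is quasiconformal, so $\Phi$ lies in $W^{1,p}_{\mathrm{loc}}$ for some $p>2$ \cite{aim}. It therefore carries null sets to null sets \cite{mm}. As the spots have full measure,
\[
1=\operatorname{area}(e\times e')\le\sum|\varphi(V)\cap e|\,|\varphi'(fV)\cap e'|,
\]
the sum taken over all spots in $\D$. The group $\pi_1Y$ acts freely on the crossing pairs $(e,e')$, with $i(\alpha,\beta)$ orbits. Summing over the orbits gives the lemma.
\end{proof}

\begin{theorem}\label{nostripes}
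If the pattern on $F^n(X)$ has no stripes, then the diameter of the image of $F^n$ is bounded in terms of $\chi_0$ and $n$. In particular, if $M$ is acylindrical, the diameter of the image of $\sigma_M$ is bounded in terms of $\chi_0$.
\end{theorem}
\begin{proof}
By Proposition \ref{test}, Lemma \ref{cross}, and the Cauchy--Schwarz inequality,
\[
i(\alpha,\beta)^2\le C^2\Ext_Y(\alpha)\Ext_{Y'}(\beta)
\]
for all $\alpha$ and $\beta$. By \eqref{ext}, we have $\Ext_Y(\beta)\le C^2\Ext_{Y'}(\beta)$ for all $\beta$, and so $d(Y,Y')\le\log C$.

When $M$ is acylindrical, distinct components of the domain of discontinuity have stabilizers that intersect trivially. So there are no stripes after one step.
\end{proof}

\section{Iterating}

The following is a version of a standard argument bounding the length of an essential annulus, compare \cite{bcsz,deblois,lo}.

\begin{lemma}\label{gone}
If the gluing is admissible, the pattern on $F^{4\chi_0}(X)$ has no stripes.
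\end{lemma}
\begin{proof}
Let $\mathcal Z_k$ be the family of stripes on $F^k(X)$, regarded as subsurfaces of $\partial_0M$ up to isotopy. Write $\mathcal Z'\preceq\mathcal Z$ if each member of $\mathcal Z'$ is isotopic into a member of $\mathcal Z$. The groups of the members of $\mathcal Z_{k+1}$ are the nontrivial intersections $A\cap H$, with $A$ coming from $\mathcal Z_k$. So the passage from $\mathcal Z_k$ to $\mathcal Z_{k+1}$ respects $\preceq$. Since $\mathcal Z_0$ is all of $\partial_0M$, we have $\mathcal Z_{k+1}\preceq\mathcal Z_k$ for all $k$.

Consider the sum of $|\chi(\mathcal Z_k)|$ and the dimension of the space of measured laminations that can be isotoped into $\mathcal Z_k$. It begins at $4\chi_0$, and neither term ever increases. If the first term is unchanged in some step, then the nonannular members have only been cut along curves. Each such cut lowers the second term, as does the loss of an annulus that is not homotopic into a remaining member. So the sum drops unless $\mathcal Z_k\preceq\mathcal Z_{k+1}$. It is therefore enough to rule out the latter when $\mathcal Z_k$ is nonempty.

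Suppose that this occurs, so that $\mathcal Z_k$ and $\mathcal Z_{k+1}$ have the same nonannular members. If they have none, they have the same annuli. Let $Z\in\mathcal Z_{k+1}$ have group $A\cap H$, and call the member of $\mathcal Z_k$ with group $A$ its predecessor. By the theory of the characteristic submanifold \cite{js,johannson}, an essential map $Z\times[0,1]\to M$ joins $\tau(Z)$ to a homeomorphic essential subsurface of the predecessor.

Start at a nonannular member if there is one, and pass to predecessors until a cycle appears. Along the cycle $|\chi|$ cannot decrease, so it is constant. The number of boundary curves then cannot increase, so it too is constant. Hence each of these subsurfaces is the entire predecessor.

If the surfaces in the cycle are closed, the components of $M$ that it visits are interval bundles, and they are glued only to one another. As $M/\tau$ is connected, this contradicts admissibility.

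Otherwise, going around the cycle permutes the oriented boundary curves, and one of them, $\gamma$, eventually returns to itself. The essential annuli traced by $\gamma$ fit together to give an element of $\pi_1(M/\tau)$ that commutes with $\gamma$ and translates along a line in the tree dual to the cutting surface. These two elements generate a nonperipheral copy of $\Z^2$, which again contradicts admissibility.
\end{proof}

\begin{proof}[Proof of the Uniform Bounded Image Theorem]
Combine Lemma \ref{gone} and Theorem \ref{nostripes}.
\end{proof}

\begin{proof}[Proof of the Uniform Fixed Point Theorem]
Let $\Phi=F^{4\chi_0}$. This map is holomorphic, and its image has diameter at most some $R=R(\chi_0)$. Fix $X$, and let $\beta$ be the Bers embedding centered at $\Phi(X)$, taken one component of $\partial_0M$ at a time. By the Kraus--Nehari theorem, the image of $\beta$ lies in the ball of radius $6$.

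Every point in the image of $\beta\circ\Phi$ is the Schwarzian derivative of a conformal map onto an $e^{2R}$--quasidisk. By Ahlfors' theorem, there is a $\delta>0$ depending only on $R$ such that any Schwarzian within $\delta$ of such a point belongs to a univalent map with a quasiconformal extension. An invariant Schwarzian with this property lies in the image of $\beta$. See Chapters II and V of \cite{lehto} for these facts.

So $(1+\delta/7)\,\beta\circ\Phi$ is again a holomorphic map into the image of $\beta$. By Royden's theorem that the Teichm\"uller and Kobayashi metrics agree, this map does not expand. Therefore
\[
\|d\Phi_X\|\le\lambda:=(1+\delta/7)^{-1}<1
\]
for every $X$. It follows that $\Phi$ has a unique fixed point $X^*$, which is then the unique fixed point of $F$, and that
\[
d\big(\Phi^j(X),X^*\big)\le\lambda^{j-1}R
\]
for all $X$ and all $j\ge1$. Since $F$ does not increase distances, the theorem follows.
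\end{proof}

\end{document}
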